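\documentclass[a4paper,leqno,10pt]{article}
\usepackage[margin=26mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\arabic*)}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\nn}{\mathbf n}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Ciso}{\mathsf C_{d,N}}
\DeclareMathOperator{\trace}{trace}

\title{A short proof of Brendle's isoperimetric inequality for varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Santilli's extension of Brendle's isoperimetric
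inequality to varifolds. The monotonicity formula controls the paraboloids
that touch a convex function from below, and Legendre duality turns this
control into a lower bound for the Jacobian of an optimal transport map.
The argument applies to every rectifiable varifold whose mass and total first
variation are finite. It needs neither $C^2$-rectifiability nor a lower
density bound.
\end{abstract}

\section{Introduction}

Let $V=\mathbf v(S,\theta)$ be a rectifiable $d$-varifold in $\R^N$,
$1\le d<N$, with weight $\mu$ and mass $0<M<\infty$. Suppose that its first
variation is a finite measure, with mean curvature $H$ and with singular part
of total variation $\sigma$. We prove that
\[
 \|\delta V\|(\R^N)=\sigma(\R^N)+\int|H|\dd\mu
 \ge\Ciso\,M^{-1/d}\int\theta^{1/d}\dd\mu ,
\]
where $\Ciso$ is Brendle's constant \eqref{eq:constant}, which is the best
possible when $N-d\le2$. This is the main theorem of
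Santilli~\cite[Theorem~6.1]{Santilli26} with two hypotheses removed: that
$\theta\ge\theta_0>0$, and that countably many $C^2$ submanifolds carry $\mu$.
The second hypothesis turns out to hold automatically; see
Corollary~\ref{cor:C2}.

Inequalities of this kind with a non-sharp constant go back to
Allard~\cite{Allard} and Michael--Simon~\cite{MichaelSimon}. For smooth
submanifolds the constant $\Ciso$ is due to Brendle~\cite{Brendle}, and
Brendle--Eichmair~\cite{BE} recovered it by optimal transport.
Han--Xu~\cite{HanXu} have since obtained the sharp smooth inequality in
codimensions three and four, an improvement that we do not address.
The Brendle--Eichmair argument was carried over to varifolds by
Gaudet~\cite{Gaudet} under additional regularity assumptions, by
Tsiamis~\cite{Tsiamis} for a class containing the compactly supported integral
varifolds, and by Santilli~\cite{Santilli26}. These three proofs differentiate
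the transport potential twice along $C^2$ submanifolds covering $V$, which for
integral varifolds come from Menne's theorem~\cite{Menne}. Their main task is
then to compare the resulting Laplacian with the distributional one. Santilli
does this by height and tilt decay estimates, and Tsiamis by blowing up
sublevel sets of the potential.

We differentiate the \emph{dual} potential instead. It is defined on a
Euclidean ball, and its inverse Hessian yields paraboloids that touch the
potential from below in the whole ambient space. The tangential trace of such
a paraboloid can be estimated from the tangent plane alone. As a result the
proof has no $C^2$ submanifolds, normal bundle, decay estimates, locality of
mean curvature, or preliminary Sobolev inequality.

Several ingredients are borrowed. The annuli and the bound for their slices
come from \cite{Brendle,BE}. The coarea formula is the usual form of mass
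balance for transport between unequal dimensions; see \cite{McCannPass}.
Step~1 in the proof of Theorem~\ref{thm:laplacian} is the mollification
argument that opens the proof of \cite[Theorem~5.1]{Santilli26}. Step~2 is the
mean value inequality of \cite{MichaelSimon}, written with Huisken's Gaussian
kernel~\cite{Huisken}. We apply it to a decreasing function of the potential
minus a supporting affine function; such functions serve as test functions in
\cite{Tsiamis}. Contact sets were used to study the second-order structure of
varifolds in \cite{Schatzle,Santilli21}.

\subsection*{Notation}

We write $q=N-d$, $B_r(a)$ for open balls in $\R^N$, $B_r=B_r(0)$, $\omega_k$
for the volume of the unit ball of $\R^k$, and $A\bullet A'=\trace(A^TA')$.
The set $S$ is Borel and countably $\cH^d$-rectifiable,
$\theta:S\to(0,\infty)$ is Borel, $\mu=\theta\,\cH^d\llcorner S$, and
$0<M=\mu(\R^N)<\infty$. For $\mu$-almost every $a$ there is a $d$-plane $T_a$
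such that
\begin{equation}\label{eq:tangent}
 \lim_{r\downarrow0}r^{-d}\int\varphi\Bigl(\frac{x-a}{r}\Bigr)\dd\mu(x)
 =\theta(a)\int_{T_a}\varphi\dd\cH^d\qquad(\varphi\in C_c(\R^N));
\end{equation}
see \cite[Theorem~11.6]{Simon}. We denote by $\Pi_a$ the orthogonal projection
onto $T_a$, so that $\delta V(X)=\int\Pi\bullet DX\dd\mu$.

Let $u:\R^N\to\R$ be convex. A pair $(\xi,A)$, with $\xi\in\R^N$ and $A\ge0$ a
symmetric $N\times N$ matrix, \emph{touches $u$ at $a$} if
\[
 u(a+y)\ge u(a)+\xi\cdot y+\tfrac12Ay\cdot y
 \qquad\text{for all sufficiently small }y\in\R^N .
\]
By convexity, $\xi$ then belongs to the subdifferential $\partial u(a)$.
Wherever $T_a$ exists we set
\[
 L_u(a)=\sup\{\Pi_a\bullet A:(\xi,A)\text{ touches $u$ at $a$}\}\in[0,\infty].
\]

\section{Optimal transport onto a rectifiable set}\label{sec:transport}

\subsection{Background}

We use three classical theorems.

\smallskip\noindent\emph{The Brenier--McCann theorem}
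\cite[Main Theorem]{McCann}. If $\alpha,\beta$ are Borel probability measures
on $\R^N$ and $\beta\ll\cL^N$, then there is a convex
$\psi:\R^N\to\R\cup\{\infty\}$, finite and differentiable $\beta$-almost
everywhere, with $(\nabla\psi)_\#\beta=\alpha$. No moment condition is needed.

\smallskip\noindent\emph{Alexandrov's theorem} \cite[Theorem~14.25]{Villani}.
If $\psi:B_1\to\R$ is convex, then for almost every $\xi\in B_1$ there is a
symmetric matrix $Q=Q(\xi)\ge0$ such that, as $\zeta\to0$,
\begin{equation}\label{eq:alexandrov}
 \begin{aligned}
 \psi(\xi+\zeta)&=\psi(\xi)+\nabla\psi(\xi)\cdot\zeta
   +\tfrac12Q\zeta\cdot\zeta+o(|\zeta|^2),\\
 \nabla\psi(\xi+\zeta)&=\nabla\psi(\xi)+Q\zeta+o(|\zeta|).
 \end{aligned}
\end{equation}
The second expansion is taken along points where $\psi$ is differentiable.

\smallskip\noindent\emph{The coarea formula} \cite[3.2.22]{Federer}.
If $W\subset\R^N$ is Borel, $F:W\to S$ is Lipschitz and $g\ge0$ is a Borel
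function on $S$, then
\begin{equation}\label{eq:coarea}
 \int_W(g\circ F)\,J_dF\dd\cL^N=\int_Sg(x)\,\cH^q(F^{-1}\{x\})\dd\cH^d(x).
\end{equation}
Here $J_dF$ is the product of the $d$ largest singular values of the
approximate differential of $F$. By additivity, the formula remains true if
$W$ is a countable union of Borel sets on each of which $F$ is Lipschitz.

\subsection{The Jacobian of the optimal map}

\begin{lemma}[Transport estimate]\label{lem:transport}
Let $0<t<1$ and $K=\{\xi\in\R^N:t<|\xi|<1\}$. There is a convex $1$-Lipschitz
function $u:\R^N\to\R$ with the following property. If $h:S\to[0,\infty)$ is
Borel and $L_u\le h$ $\mu$-almost everywhere, then for $\mu$-almost every $x$
the set $\partial u(x)$ lies in an affine $q$-plane, and
\begin{equation}\label{eq:transport}
 \frac{\cL^N(K)}{M}\,\theta(x)
 \le\Bigl(\frac{h(x)}{d}\Bigr)^d\,\cH^q\bigl(K\cap\partial u(x)\bigr).
\end{equation}
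\end{lemma}

\begin{proof}
\emph{Step 1: the potentials.}
Let $\psi$ be a convex function whose gradient pushes the normalized Lebesgue
measure on $K$ forward to $\mu/M$. As $\psi$ is finite almost everywhere on
$K$, it is finite on the convex hull $B_1$ of $K$. It is also bounded below
there, by a supporting affine function. Hence
\[
 u(x)=\sup_{\xi\in B_1}\{x\cdot\xi-\psi(\xi)\}\qquad(x\in\R^N)
\]
is finite, convex and $1$-Lipschitz.

Given $h$, let $G\subset S$ be a Borel set of full $\mu$-measure on which the
tangent plane exists and $L_u\le h$. Almost every $\xi\in K$ satisfies
\eqref{eq:alexandrov} and $\nabla\psi(\xi)\in G$. Let $W\subset K$ be a Borel
set of such points with $\cL^N(K\setminus W)=0$, and put $F=\nabla\psi|_W$.
By \eqref{eq:alexandrov} and \cite[3.1.8]{Federer}, we may assume that $W$ is a
countable union of Borel sets on which $F$ is Lipschitz. Thus
\eqref{eq:coarea} holds with $J_dF=\kappa_1\cdots\kappa_d$, where
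$\kappa_1\ge\dots\ge\kappa_N\ge0$ are the eigenvalues of $Q$.

\medskip\noindent\emph{Step 2: inverting the Hessian.}
Fix $\xi\in W$ and $\varepsilon>0$, and put $a=F(\xi)$ and
$A=(Q+\varepsilon I)^{-1}$. Since $a=\nabla\psi(\xi)$, we have
$u(a)=a\cdot\xi-\psi(\xi)$. For small $y$, \eqref{eq:alexandrov} gives
$\psi(\xi+Ay)\le\psi(\xi)+a\cdot Ay+\frac12Ay\cdot y$, and therefore
\[
 u(a+y)\ge(a+y)\cdot(\xi+Ay)-\psi(\xi+Ay)
 \ge u(a)+\xi\cdot y+\tfrac12Ay\cdot y .
\]
So $(\xi,A)$ touches $u$ at $a$. In particular
$F^{-1}\{a\}\subset K\cap\partial u(a)$. The trace of $A$ over a $d$-plane is
at least the sum of its $d$ smallest eigenvalues, whence
\[
 h(a)\ge\Pi_a\bullet A\ge\sum_{i=1}^d\frac1{\kappa_i+\varepsilon}
 \ge d\prod_{i=1}^d(\kappa_i+\varepsilon)^{-1/d}.
\]
Letting $\varepsilon\downarrow0$, we find $1\le(h\circ F/d)^dJ_dF$ on $W$.
For a Borel set $E\subset S$, integrate this over $F^{-1}(E)$ and use
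\eqref{eq:coarea}:
\[
 \frac{\cL^N(K)}{M}\int_E\theta\dd\cH^d=\cL^N(F^{-1}(E))
 \le\int_E\Bigl(\frac{h(x)}d\Bigr)^d\cH^q(F^{-1}\{x\})\dd\cH^d(x).
\]
Since $E$ is arbitrary, \eqref{eq:transport} follows.

\medskip\noindent\emph{Step 3: the subdifferential.}
Let $a\in G$, and write two given points of $\partial u(a)$ as $\xi\pm e$. Then
$u(a+y)\ge u(a)+\xi\cdot y+|e\cdot y|$, so $(\xi,k\,e\otimes e)$ touches $u$ at
$a$ for every $k>0$. Thus $k|\Pi_ae|^2\le h(a)$ for all $k$, and $\Pi_ae=0$.
Hence $\partial u(a)$ lies in a translate of $T_a^\perp$.
\end{proof}

\section{A bound for the tangential Laplacian of a convex function}
\label{sec:laplacian}

In this section $\lambda=\|\delta V\|$ is assumed to be a finite measure. There
is then a Borel unit vector field $\nn$ with
\begin{equation}\label{eq:first-variation}
 \int\Pi\bullet DX\dd\mu=\int\nn\cdot X\dd\lambda
\end{equation}
for $X\in C^1_c(\R^N;\R^N)$. Because $\mu$ and $\lambda$ are finite, multiplying
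by cutoffs $\chi(\cdot/R)$ and letting $R\to\infty$ extends
\eqref{eq:first-variation} to all $C^1$ fields for which $X$ and $DX$ are
bounded.

\begin{theorem}[Laplacian bound]\label{thm:laplacian}
For every convex $1$-Lipschitz $u:\R^N\to\R$ there is a Borel function
$h:S\to[0,\infty)$ such that
\[
 L_u\le h\quad\mu\text{-almost everywhere},\qquad
 \int h\dd\mu\le\lambda(\R^N).
\]
\end{theorem}

\begin{proof}
\emph{Step 1: the choice of $h$.}
Let $u_k$ be the convolution of $u$ with an even nonnegative mollifier
supported in $B_{1/k}$. Then $u\le u_k\le u+1/k$, $|\nabla u_k|\le1$, and
$D^2u_k$ is nonnegative and bounded. The measures
\[
 \nu_k=(\Pi\bullet D^2u_k)\,\mu+(1-\nn\cdot\nabla u_k)\,\lambda
\]
are nonnegative, and \eqref{eq:first-variation} with $X=\nabla u_k$ shows that
each has mass $\lambda(\R^N)$. Along a subsequence they converge in the dual of
$C_0(\R^N)$ to a measure $\nu\ge0$ with $\nu(\R^N)\le\lambda(\R^N)$. Let $h\mu$
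be the part of $\nu$ that is absolutely continuous with respect to $\mu$. Then
$\int h\dd\mu\le\lambda(\R^N)$.

For $\mu$-almost every $a$, \eqref{eq:tangent} holds and, by Besicovitch's
differentiation theorem, $\nu(B_r(a))/\mu(B_r(a))$ tends to $h(a)$ while
$\lambda(B_r(a))/\mu(B_r(a))$ has a finite limit as $r\downarrow0$. Fix such a
point, translate it to the origin, and let $(\xi,A)$ touch $u$ there. We must
show that $\Pi_0\bullet A\le h(0)$.

\medskip\noindent\emph{Step 2: a mean value inequality.}
For $s>0$ let $\Phi_s(x)=(4\pi s)^{-d/2}e^{-|x|^2/4s}$. Then
\begin{equation}\label{eq:heat}
 \Pi\bullet D^2\Phi_s=\Bigl(\frac{|\Pi x|^2}{4s^2}-\frac d{2s}\Bigr)\Phi_s
 \le\partial_s\Phi_s .
\end{equation}
Put $w(x)=u(x)-u(0)-\xi\cdot x$ and $w_k(x)=u_k(x)-u(0)-\xi\cdot x$. Since
$\xi\in\partial u(0)$, we have $|\xi|\le1$ and $w_k\ge w\ge0$. Given
$\varepsilon>0$, set
\[
 f_k=e^{-w_k/\varepsilon}\in(0,1],\qquad X=f_k\nabla\Phi_s-\Phi_s\nabla f_k .
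\]
Note that $\nabla f_k=-\varepsilon^{-1}f_k(\nabla u_k-\xi)$ and
$D^2f_k\ge-\varepsilon^{-1}f_kD^2u_k$. The mixed terms in $\Pi\bullet DX$
cancel, so \eqref{eq:heat} and $\nn\cdot\xi\le1$ give
\begin{align*}
 \Pi\bullet DX&=f_k\,\Pi\bullet D^2\Phi_s-\Phi_s\,\Pi\bullet D^2f_k
 \le f_k\,\partial_s\Phi_s+\varepsilon^{-1}f_k\Phi_s\,\Pi\bullet D^2u_k,\\
 \nn\cdot X&\ge-|\nabla\Phi_s|-\varepsilon^{-1}f_k\Phi_s\,(1-\nn\cdot\nabla u_k).
\end{align*}
Insert these in \eqref{eq:first-variation}. The two terms containing
$\varepsilon^{-1}$ combine to $\varepsilon^{-1}\int f_k\Phi_s\dd\nu_k$. Using
$f_k\le1$ and letting $k\to\infty$, we obtain
\begin{equation}\label{eq:monotonicity}
 \frac{\mathrm d}{\mathrm ds}\int e^{-w/\varepsilon}\Phi_s\dd\mu
 \ge-\frac1\varepsilon\int\Phi_s\dd\nu-\int|\nabla\Phi_s|\dd\lambda .
\end{equation}

\medskip\noindent\emph{Step 3: passage to the tangent plane.}
If $\gamma$ is a finite measure and $\gamma(B_r)/(\omega_dr^d)\to\Theta<\infty$
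as $r\downarrow0$, then $r^{-d}\gamma(B_r)$ is bounded on $(0,\infty)$, and
dominated convergence gives
\[
 \int\Phi_s\dd\gamma
 =\int_0^\infty\frac{\gamma(B_{r\sqrt s})}{(4\pi s)^{d/2}}\,
   \frac r2\,e^{-r^2/4}\dd r\longrightarrow\Theta\qquad(s\downarrow0).
\]
Apply this to $\mu$, $\nu$ and $\lambda$, and note that
$2s|\nabla\Phi_s|=|x|\Phi_s\le C\sqrt s\,\Phi_{2s}$. As $s\downarrow0$,
\begin{equation}\label{eq:limits}
 \begin{aligned}
 \int\Phi_s\dd\mu&\to\theta(0),&\qquad
 \int|x|\Phi_s\dd\mu&=O(s^{1/2}),\\
 \int\Phi_s\dd\nu&\to\theta(0)h(0),&\qquad
 \int|\nabla\Phi_s|\dd\lambda&=O(s^{-1/2}).
 \end{aligned}
\end{equation}
For fixed $\varepsilon$ the function $e^{-w/\varepsilon}$ is Lipschitz and
equals $1$ at the origin, so $\int e^{-w/\varepsilon}\Phi_s\dd\mu\to\theta(0)$.
Integrating \eqref{eq:monotonicity} from $0$ to $s$ therefore yields
\begin{equation}\label{eq:mean-value}
 \int e^{-w/\varepsilon}\Phi_s\dd\mu
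 \ge\theta(0)-\frac s\varepsilon\bigl(\theta(0)h(0)+o(1)\bigr)-O(s^{1/2}),
\end{equation}
where $o(1)$ and $O(s^{1/2})$ do not depend on $\varepsilon$.

Fix $\tau>0$ and take $\varepsilon=s/\tau$. We have $w\ge0$ everywhere and
$w(x)\ge\frac12Ax\cdot x$ on some ball $B_\delta$. Hence
\[
 e^{-\tau w(x)/s}\le\varphi(x/\sqrt s)+|x|/\delta\quad(x\in\R^N),
 \qquad\text{where }\varphi(y)=e^{-\tau Ay\cdot y/2}\le1 .
\]
By \eqref{eq:limits}, the integral of $|x|/\delta$ against $\Phi_s\mu$ tends to
zero, and the set $\{|x|>R\sqrt s\}$ has $\Phi_s\mu$-measure at most $C/R$ for
small $s$. So \eqref{eq:tangent}, with $r=\sqrt s$, applies to the function
$\varphi\Phi_1$. Letting $s\downarrow0$ in \eqref{eq:mean-value} and dividing
by $\theta(0)$, we get
\[
 \int_{T_0}e^{-\tau Ay\cdot y/2}\,\Phi_1(y)\dd\cH^d(y)\ge1-\tau h(0)
 \qquad(\tau>0).
\]
On $T_0$, $\Phi_1$ is the centered Gaussian probability density with covariance
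$2I$. Both sides thus equal $1$ at $\tau=0$, and comparing their right
derivatives there gives
\[
 \Pi_0\bullet A=\int_{T_0}\tfrac12(Ay\cdot y)\,\Phi_1(y)\dd\cH^d(y)\le h(0).
 \qedhere
\]
\end{proof}

\section{The isoperimetric inequality}\label{sec:isoperimetric}

Brendle's constant is
\begin{equation}\label{eq:constant}
 \Ciso=d\,\omega_d^{1/d}\quad\text{if }q=1,\qquad
 \Ciso=d\Bigl(\frac{N\omega_N}{q\,\omega_q}\Bigr)^{1/d}\quad\text{if }q\ge2 .
\end{equation}
The identity $(d+2)\omega_{d+2}=2\pi\omega_d$ shows that
$\mathsf C_{d,d+2}=\mathsf C_{d,d+1}$.

\begin{theorem}[Isoperimetric inequality for rectifiable varifolds]
\label{thm:main}
Let $1\le d<N$, and let $V=\mathbf v(S,\theta)$ be a rectifiable $d$-varifold in
$\R^N$ with weight $\mu$ and mass $0<M<\infty$. Suppose that
$\delta V=-H\mu+\eta\sigma$, with $H\in L^1(\mu;\R^N)$, a finite measure
$\sigma\perp\mu$, and $|\eta|=1$ $\sigma$-almost everywhere. Then
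$\theta^{1/d}\in L^1(\mu)$ and
\begin{equation}\label{eq:main}
 \sigma(\R^N)+\int|H|\dd\mu\ge\Ciso\,M^{-1/d}\int\theta^{1/d}\dd\mu .
\end{equation}
If $\theta\ge\theta_0>0$ $\mu$-almost everywhere, the right side is at least
$\Ciso\,\theta_0^{1/d}M^{(d-1)/d}$.
\end{theorem}

\begin{proof}
The left side of \eqref{eq:main} is $\|\delta V\|(\R^N)$. If $q=1$, regard $V$
as a varifold in $\R^N\times\{0\}\subset\R^{N+1}$. This changes neither side of
\eqref{eq:main}, so we may assume $q\ge2$.

Fix $0<t<1$, take $K$ and $u$ from Lemma~\ref{lem:transport}, and let $h$ be
the function that Theorem~\ref{thm:laplacian} assigns to $u$. An affine
$q$-plane $P$ at distance $\varrho$ from the origin satisfies
\[
 \cH^q(K\cap P)
 =\omega_q\bigl[(1-\varrho^2)_+^{q/2}-(t^2-\varrho^2)_+^{q/2}\bigr]
 \le\tfrac q2\,\omega_q(1-t^2),
\]
because $z\mapsto z_+^{q/2}$ has Lipschitz constant $q/2$ on $(-\infty,1]$.
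Since $\cL^N(K)=\omega_N(1-t^N)$, taking $d$th roots in \eqref{eq:transport}
and integrating gives
\[
 \|\delta V\|(\R^N)\ge\int h\dd\mu
 \ge d\Bigl(\frac{2\,\omega_N(1-t^N)}{q\,\omega_q(1-t^2)}\Bigr)^{1/d}
 M^{-1/d}\int\theta^{1/d}\dd\mu .
\]
In particular the last integral is finite. As $t\uparrow1$ we have
$2(1-t^N)/(1-t^2)\to N$, which proves \eqref{eq:main}. The final assertion
follows from $\int\theta^{1/d}\dd\mu\ge\theta_0^{1/d}M$.
\end{proof}

\begin{remark}
A flat unit $d$-disk of constant multiplicity $\theta_0$ has $H=0$,
$M=\theta_0\omega_d$ and $\sigma(\R^N)=\theta_0d\omega_d$. It gives equality in
\eqref{eq:main} when $q\le2$, so the constant cannot be improved in these
codimensions.
\end{remark}

\begin{corollary}[Integral varifolds]
Every integral $d$-varifold $V$ in $\R^N$ with mass $0<M<\infty$ satisfies
$\|\delta V\|(\R^N)\ge\Ciso\,M^{(d-1)/d}$.
\end{corollary}

\begin{proof}
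If the left side is finite, Theorem~\ref{thm:main} applies with $\theta_0=1$.
\end{proof}

We close with a by-product that was not used above. It was proved by
Menne~\cite[Theorem~1]{Menne} for integral varifolds, together with a locality
property of $H$ that we do not reprove, and by Santilli~\cite{Santilli21} for
varifolds with bounded mean curvature and a lower density bound.

\begin{corollary}[$C^2$-rectifiability]\label{cor:C2}
Let $V$ be a rectifiable $d$-varifold with locally bounded first variation in
an open set $\Omega\subset\R^N$. Then countably many $d$-dimensional $C^2$
submanifolds cover $\|V\|$-almost all of $\Omega$.
\end{corollary}

\begin{proof}
For $0\le\chi\in C_c^1(\Omega)$ we have
$\delta(\chi V)(X)=\delta V(\chi X)-\int\Pi\nabla\chi\cdot X\dd\|V\|$. So
$\chi V$ has finite mass and finite total first variation in $\R^N$, and it
suffices to treat nonzero varifolds of this kind. By Lemma~\ref{lem:transport}
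and Theorem~\ref{thm:laplacian}, there is a convex $u:\R^N\to\R$ with
$\cH^q(\partial u(x))>0$, and hence $\dim\partial u(x)\ge q$, for $\mu$-almost
every $x$. Alberti~\cite{Alberti} proved that, for any convex $u:\R^N\to\R$,
the set $\{x:\dim\partial u(x)\ge N-d\}$ is covered up to an $\cH^d$-null set
by countably many $d$-dimensional $C^2$ submanifolds.
\end{proof}

\end{document}
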